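# Wild fibrations and the positivity of canonical divisors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the numerical form of Iitaka's conjecture for every morphism $f\colon X\to C$ from a smooth projective variety onto a curve in characteristic $p$, with no hypothesis on the fibres. In particular, if $C$ and the generic fibre are of general type, then so is $X$. The semipositivity theorem is false in this generality, and we replace it by positivity of $K_X-c\,f^*K_C$, where $c>0$ is an $F$-pure threshold of the fibres. When $K_X$ is relatively nef and $C$ is not rational, we show that this divisor is nef for $c$ equal to the log canonical threshold, and that this constant is optimal.

**Contents.** 1. Introduction · 2. Preliminaries · 3. Base ideals on the generic fibre · 4. Proof of Theorem V · 5. Semipositivity · 6. An example

## 1. Introduction

Let $f\colon X\to C$ be a surjective morphism from a smooth projective variety to a smooth projective curve, with generic fibre $X_\eta$. Over the complex numbers, the work of Fujita, Kawamata and Viehweg [Fuj78, Kaw82, Vie83] shows that $K_X-f^*K_C$ inherits the positivity of $K_{X_\eta}$. This is the source of Iitaka's inequality
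$$\kappa(X)\ge\kappa(X_\eta)+\kappa(C),\tag{1.1}$$
and of Nakayama's version of it for the numerical dimension [Nak04],
$$\kappa_\sigma(X)\ge\kappa_\sigma(X_\eta)+\kappa(C).\tag{1.2}$$

In characteristic $p$ the generic fibre is still regular, but $f$ can be *wild*: every closed fibre can have singularities worse than log canonical. Raynaud [Ray78] constructed wild fibrations for which $K_X-f^*K_C$ is not pseudo-effective although $K_{X_\eta}$ is. Cascini, Ejiri, Kollár and Zhang [CEKZ21] later showed that Iitaka's conjecture, stated for arbitrary fibrations, fails in every positive characteristic. Over a curve, both inequalities have remained open. The cases known to us restrict the dimension or the singularities of the fibres, or assume that the generic fibre is already minimal.

Here we settle (1.2) for all fibrations over curves, in every dimension and every characteristic.

**Main Theorem** (Theorems I and II). *Inequality (1.2) holds for every surjective morphism from a smooth projective variety to a smooth projective curve over an algebraically closed field of characteristic $p$. If $X_\eta$ and $C$ are of general type, then so is $X$.*

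The reason is that wildness can destroy only part of the contribution of $K_C$. The part that survives is measured by the singularities of the fibres.

### 1.1. Main results on subadditivity

Let $n=\dim X$ and let $g$ be the genus of $C$. Write $\operatorname{fpt}(f)$ for the supremum, over closed points $a\in C$, of the $F$-pure thresholds of the pairs $(X,X_a)$. Define $\operatorname{lct}(f)$ in the same way from log canonical thresholds. Then
$$0<\operatorname{fpt}(f)\le\operatorname{lct}(f)\le1,$$
and both numbers equal $1$ if some fibre is smooth; see Section 2.3 and [TW04].

**Theorem I** (Corollary 4.3). *Suppose that $g\ge1$. If $K_{X_\eta}$ is pseudo-effective, then so is $K_X-\operatorname{fpt}(f)\,f^*K_C$. Moreover, (1.2) holds.*

For $g=0$, inequality (1.2) is empty. We also obtain an analogue of Kawamata's inequality for volumes [Kaw07].

**Theorem II** (Corollary 4.3). *If $g\ge2$, then*
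$$\operatorname{vol}(X)\ge n\cdot\operatorname{fpt}(f)\cdot(2g-2)\cdot\operatorname{vol}(X_\eta).$$
*In particular, (1.1) holds when $g\ge2$ and $X_\eta$ is of general type.*

The closest earlier results are due to Ejiri and Patakfalvi. Ejiri [Eji22] proves an analogue of Nakayama's inequality when the generic fibre has nef canonical divisor. He also treats Iitaka's inequality over a base of general type when $K_X$ is relatively semi-ample. Patakfalvi [Pat20] proves that the relative canonical divisor is pseudo-effective when the geometric generic fibre is not uniruled. Other cases of (1.1) are known under Frobenius-stability hypotheses [Eji17, Pat18], in relative dimension one [CZ15], and for threefolds [BCZ18, EZ18, Zha19].

**Remark 1.1.** We do not prove (1.1) in general. By Theorem I it holds whenever $\kappa(X)=\kappa_\sigma(X)$, so over a curve Iitaka's conjecture is reduced to abundance.

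### 1.2. Main results on semipositivity

For relatively minimal fibrations we determine the best constant.

**Theorem III** (Theorem 5.1). *If $g\ge1$ and $K_X$ is $f$-nef, then $K_X-\operatorname{lct}(f)\,f^*K_C$ is nef.*

**Theorem IV** (Proposition 6.1). *Let $q>1$ be a power of $p$ and let $r>1$ be prime to $p$. There is a smooth surface $X$ and a fibration $f\colon X\to C$ with integral fibres, with $g\ge2$, $K_X$ $f$-nef and $\operatorname{lct}(f)=\frac1q+\frac1r$, such that $K_X-c\,f^*K_C$ is not nef for any $c>\operatorname{lct}(f)$.*

Semipositivity for families with $F$-pure general fibre is due to Patakfalvi [Pat14]. A fraction of the canonical divisor of the base also appears in Witaszek's canonical bundle formula in relative dimension one [Wit21].

**Remark 1.2.** By Theorem IV, no positive constant independent of $f$ works in Theorem III. We do not know whether Theorem I holds with $\operatorname{lct}(f)$ in place of $\operatorname{fpt}(f)$. Nor do we know whether it holds with an absolute constant when the fibres are connected.

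Theorem III is proved by a form of Mori's bend-and-break [Mor79]. The space of $m$-jets along a curve $B\to X$ has height $(K_X\cdot B)\log m+O(1)$. This harmonic sum is familiar from Green–Griffiths and Demailly [GG80, Dem11]. Jets are used to construct rational curves in the recent paper [Jets]. We know that paper only by its title, and we claim no novelty for the case $c=0$ of Section 5.

The additional step is to cut the jet space by the equations of the fibres. Each non-redundant equation lowers the height by a multiple of $f^*K_C\cdot B$. By the formula of Mustață and Zhu [Mus02, Zhu17], asymptotically at least a proportion $\operatorname{lct}(f)$ of the equations are non-redundant.

### 1.3. A refinement of Theorem I

Theorems I and II come from a statement about direct images, which also allows some bases of higher dimension. The notation is explained in Section 2.

**Theorem V** (Theorem 4.2). *Let $f\colon X\to Y$ be a surjective morphism of smooth projective varieties with $\dim Y\ge1$, and put $\gamma=\operatorname{fpt}(f)$. Let $N$ be a nef $\mathbb Q$-divisor on $Y$ such that $\Omega_Y\langle-N\rangle$ is nef.*

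1. *If $K_{X_\eta}$ is pseudo-effective, then so is $K_X-\gamma f^*N$.*
2. *For every divisor $A$ on $X$ there is a divisor $A'$ such that, for all $m\ge1$, the sheaf $f_*\mathcal O_X(mK_X+A')$ contains a direct sum of $h^0(X_\eta,mK_X+A)$ copies of $\mathcal O_Y(\lfloor m\gamma N\rfloor)$.*

The proof adds one copy of $K_X$ at a time, following Siu's proof of the invariance of plurigenera in the form given by Păun [Siu98, Pău07]. We replace the $L^2$ extension theorem by the trace of the absolute Frobenius of $X$, which only requires the total space to be regular.

The gain of $\gamma N$ at each step comes from the canonical filtration of $F^{e*}F^e_*\mathcal O_Y$; see [Sun08]. Its $j$-th step is at least as positive as $jN$. For $j$ up to about $\gamma p^e$, this step is still large enough for the trace to be surjective on it.

### 1.4. Organization of the paper

Section 2 collects what we need about nef bundles, Frobenius traces and thresholds. Section 3 contains the inductive step. In Section 4 we run the induction and deduce Theorems V, I and II. Section 5, which is independent of Sections 3 and 4, proves Theorem III. The surfaces of Theorem IV are described in Section 6.

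### 1.5. Notation and conventions

We work over an algebraically closed field $k$ of characteristic $p>0$. The absolute Frobenius is $F$, and $q=p^e$. A divisor has integer coefficients unless it is called a $\mathbb Q$-divisor.

In Sections 2–4, $f\colon X\to Y$ is a surjective morphism of smooth projective varieties of dimensions $n$ and $d\ge1$, and $N$ is as in Theorem V. We fix very ample divisors $H$ on $X$ and $H_Y$ on $Y$. The canonical divisor of $X_\eta$ is the restriction of $K_X$. Dimensions of cohomology groups on $X_\eta$ are taken over $k(Y)$.

For a regular projective variety $V$ over a field, $\kappa_\sigma(V)$ is the largest integer $l\ge0$ such that $\limsup_m h^0(V,mK_V+A)/m^l>0$ for some divisor $A$. It is $-\infty$ if there is no such $l$. We put
$$\operatorname{vol}(V)=\limsup_m\ (\dim V)!\,h^0(V,mK_V)/m^{\dim V},$$
and call $V$ of general type if $\operatorname{vol}(V)>0$.

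## 2. Preliminaries

### 2.1. Nef vector bundles

Let $\mathcal E$ be a vector bundle and $R$ a $\mathbb Q$-divisor on $Y$. The twist $\mathcal E\langle R\rangle$ is *nef* if, for every morphism $B\to Y$ from a smooth projective curve, each quotient line bundle of $\mathcal E|_B$ has degree at least $-R\cdot B$.

Nefness passes to quotients and extensions. It also passes to tensor products, by [Bar71]. If $\mathcal E\langle R\rangle$ is nef and $R'-R$ is ample, then $\mathcal O(1)+R'$ is ample on $\mathbb P(\mathcal E)$. In that case $\operatorname{Sym}^l\mathcal E\otimes\mathcal O_Y(lR')$ is globally generated for all sufficiently divisible $l$.

Let $\mathcal I$ be the kernel of the multiplication map $\mathcal O_Y\otimes_{\mathcal O_Y^q}\mathcal O_Y\to\mathcal O_Y$.

**Lemma 2.1.** *Let $\mathcal V$ be a direct sum of copies of $\mathcal O_Y(-G)$. Regard*
$$\mathcal E=\mathcal I^j\cdot(\mathcal O_Y\otimes_{\mathcal O_Y^q}\mathcal V)$$
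*as an $\mathcal O_Y$-module through the left factor. Then $\mathcal E$ is a vector bundle, and $\mathcal E\langle G-aN\rangle$ is nef for every rational number $a\le j$.*

*Proof.* In étale coordinates $y_1,\dots,y_d$ we have
$$\mathcal O_Y\otimes_{\mathcal O_Y^q}\mathcal O_Y=\mathcal O_Y[\delta_1,\dots,\delta_d]/(\delta_1^q,\dots,\delta_d^q),\qquad\delta_i=1\otimes y_i-y_i\otimes1.$$
So $\mathcal I^i/\mathcal I^{i+1}$ is a locally free quotient of $\Omega_Y^{\otimes i}$, and its twist by $-iN$ is nef. The sheaf $\mathcal E$ is an iterated extension of the bundles $\mathcal I^i/\mathcal I^{i+1}\otimes\mathcal V$ with $i\ge j$. Since $N$ is nef, the lemma follows. ∎

### 2.2. The Frobenius trace

For each divisor $M$ on $X$, the iterated Cartier operator gives a surjection
$$\operatorname{Tr}^e\colon F^e_*\mathcal O_X(K_X+qM)\to\mathcal O_X(K_X+M).$$
It satisfies $\operatorname{Tr}^e(z^qs)=z\operatorname{Tr}^e(s)$. For a closed point $x$ and $h\in\mathcal O_{X,x}$, the map $s\mapsto\operatorname{Tr}^e(hs)$ is surjective at $x$ if and only if $h\notin\mathfrak m_x^{[q]}$ [Fed83].

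The following device is due to Keeler [Kee08]; see also [Sch14].

**Lemma 2.2.** *Let $V$ be a variety that is projective over an affine variety, let $H_V$ be relatively very ample, and let $D$ be a divisor on $V$. If $H^i(V,D-qiH_V)=0$ for $1\le i\le\dim V$, then $F^e_*\mathcal O_V(D)$ is globally generated.*

*Proof.* By the projection formula, $F^e_*\mathcal O_V(D)$ is $0$-regular in the sense of Castelnuovo–Mumford. Such sheaves are globally generated [Laz04, §1.8]. ∎

### 2.3. Thresholds

For a closed point $y\in Y$, let $\nu_y(q)$ be the largest $j$ such that
$$\mathfrak m_y^j\mathcal O_{X,x}\not\subset\mathfrak m_x^{[q]}\quad\text{for every closed point }x\in f^{-1}(y).$$
We define $\operatorname{fpt}(f)=\sup_{y,q}\nu_y(q)/q$.

**Lemma 2.3.** *We have $0<\operatorname{fpt}(f)\le d$. For every $c<\operatorname{fpt}(f)$ there is a closed point $y$ with $\nu_y(q)\ge cq$ for all large $q$.*

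*Proof.* The upper bound follows from $\mathfrak m_y^{d(q-1)+1}\subset\mathfrak m_y^{[q]}$.

For the lower bound, take $0\ne t\in\mathfrak m_y$. Let $\mu$ bound the order of vanishing of $f^*t$ at the closed points of $f^{-1}(y)$. If $j\mu<q$, then $f^*t^j\notin\mathfrak m_x^q$ at all of these points. Hence $\operatorname{fpt}(f)\ge1/\mu$.

Flatness of Frobenius gives $\nu_y(pq)\ge p\,\nu_y(q)$, which implies the last assertion. ∎

Now let $Y=C$ be a curve. Log canonical thresholds are defined using all divisors over $X$. We write $J_j(V)$ for the scheme of $j$-jets of $V$. Zhu's theorem [Zhu17], proved in characteristic zero by Mustață [Mus02], states that for an effective divisor $D\ne0$ on $X$,
$$\operatorname{lct}(X,D)=n-\sup_j\frac{\dim J_j(D)}{j+1}.$$

**Lemma 2.4.** *Let $c<\operatorname{lct}(f)$ and $j\ge0$. Then $\dim J_j(X_a)\le(j+1)(n-c)$ for all but finitely many closed points $a\in C$.*

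*Proof.* By Zhu's theorem the bound holds for some point $a_0$. Rescaling jets contracts $J_j(X_a)$ onto the constant jets, so every irreducible component of $J_j(X_a)$ contains a constant jet.

Consider the set of $x\in X$ such that the fibre of $J_j(X/C)\to C$ has dimension greater than $(j+1)(n-c)$ at the constant jet $x$. It is closed, by semicontinuity of fibre dimension. Its image in $C$ is closed and does not contain $a_0$, so it is finite. ∎

## 3. Base ideals on the generic fibre

This section shows that adding $K_X$ to a divisor allows us to subtract almost $\gamma f^*N$ while keeping a given bound on the base ideal over the generic point. We write $\mathfrak b(L)$ for the base ideal of the complete linear system $|L|$ on $X$.

### 3.1. Controlled divisors

**Definition 3.1.** Let $L$ be a $\mathbb Q$-divisor and $Z$ an effective $\mathbb Q$-divisor on $X$. We write $L\succeq Z$ if there is an integer $r\ge1$ such that $rL$ and $rZ$ are integral and
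$$\mathfrak b(rL)|_{X_\eta}\supset\mathcal O_{X_\eta}(-rZ).$$

If this holds for $r$, it holds for all multiples of $r$. Relations of this kind can be added and multiplied by positive rational numbers. They persist when $Z$ is enlarged or an ample $\mathbb Q$-divisor is added to $L$. If $L\succeq Z$ for some $Z$, then a multiple of $L$ has a nonzero section.

**Lemma 3.2.** *Let $L$ be a divisor and $Z$ an effective divisor on $X$. Let $R$ be a $\mathbb Q$-divisor on $Y$ with $L+f^*R\succeq Z$. Then for all large $q$ there are divisors $G_q$ on $Y$ with the following properties.*

1. *The $\mathbb Q$-divisors $G_q-qR$ take only finitely many values.*
2. *The generic fibre of the image of the evaluation map*
$$\mathcal V_q:=H^0(X,K_X+qL+f^*G_q)\otimes\mathcal O_Y(-G_q)\longrightarrow f_*\mathcal O_X(K_X+qL)$$
*contains $H^0(X_\eta,K_X+q(L-Z))$.*

*Proof.* Choose $r$ as in Definition 3.1, with $rR$ integral. Let $W=H^0(X,rL+rf^*R)$, let $\mathfrak b$ be its base ideal on $X_\eta$, and put $S=k(Y)\otimes_k\operatorname{Sym}W$. For $0\le i<r$, the graded sheaf
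$$\bigoplus_{l\ge0}\mathfrak b^l\cdot\mathcal O_{X_\eta}(K_X+(i+lr)L)$$
is a quotient of $\mathcal O_{X_\eta}(K_X+iL)\otimes_{k(Y)}S$. It therefore defines a coherent sheaf on $X_\eta\times\operatorname{Spec}S$. Since $X_\eta$ is proper, its global sections form a finitely generated graded $S$-module.

Choose $l_0$ such that these $r$ modules are generated in degrees at most $l_0$. Then choose $G$ such that $f_*\mathcal O_X(K_X+(i+l_0r)L)\otimes\mathcal O_Y(G)$ is globally generated for $0\le i<r$.

Write $q=i+lr$ with $l\ge l_0$. As $\mathcal O_{X_\eta}(-qZ)\subset\mathfrak b^l$, we get
$$H^0(X_\eta,K_X+q(L-Z))\subset S_{l-l_0}\cdot H^0(X_\eta,K_X+(i+l_0r)L).$$
So $G_q=G+(l-l_0)rR$ has both properties. ∎

### 3.2. Adding the canonical divisor

**Proposition 3.3.** *Let $L$, $Z$ and $R$ be as in Lemma 3.2, and assume that $L-Z-nH$ is $f$-ample. Let $0\le c<\operatorname{fpt}(f)$ be rational, and let $P$ be an ample $\mathbb Q$-divisor on $Y$. Then*
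$$K_X+L+f^*(R+P-cN)\succeq Z.$$

*Proof.* Put $M=L-Z$. Choose $y$ as in Lemma 2.3 and an affine neighbourhood $U$ of $y$. Fix $q$ so large that Lemma 3.2 applies and the following hold:

- $j:=\nu_y(q)\ge cq$;
- $q(R+P)-G_q$ is ample;
- $F^e_*\mathcal O(K_X+qM)$ is globally generated on $X_U=f^{-1}(U)$.

The last condition holds for large $q$ by Lemma 2.2 and Serre vanishing, because $M-iH$ is $f$-ample for $i\le n$.

Since $\operatorname{Tr}^e(b^qs)^q=b^q\operatorname{Tr}^e(s)^q$, there is an $\mathcal O_Y$-linear map
$$\Theta\colon\mathcal O_Y\otimes_{\mathcal O_Y^q}f_*\mathcal O_X(K_X+qL)\to f_*\mathcal O_X(q(K_X+L)),\qquad a\otimes s\mapsto a\operatorname{Tr}^e(s)^q.$$
Let $\mathcal E=\mathcal I^j\cdot(\mathcal O_Y\otimes_{\mathcal O_Y^q}\mathcal V_q)$. Composing $\Theta$ with evaluation gives a map
$$f^*\mathcal E\to\mathcal O_X(q(K_X+L)).\tag{3.1}$$

*Claim. On $X_\eta$, the image of (3.1) contains $\mathcal O(q(K_X+M))$.*

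Let $t_1,\dots,t_j\in\mathcal O(U)$ vanish at $y$, and let $s\in H^0(X_U,K_X+qM)$. Consider
$$\theta=\Theta\Big(\prod_{i=1}^j(1\otimes t_i-t_i\otimes1)\cdot(1\otimes s)\Big)\in H^0(X_U,q(K_X+M)).$$
By Lemma 3.2(2), the restriction of $\theta$ to $X_\eta$ lies in the image of the generic fibre of $\mathcal E$. Expanding the product, we find
$$\theta\equiv\operatorname{Tr}^e(t_1\cdots t_j\,s)^q\pmod{\mathfrak m_y\cdot\mathcal O(q(K_X+M))}.$$

Let $x$ be a closed point of $f^{-1}(y)$. By the definition of $j$, we can choose the $t_i$ with $t_1\cdots t_j\notin\mathfrak m_x^{[q]}$. The map $\operatorname{Tr}^e(t_1\cdots t_j\,\cdot\,)$ is then surjective at $x$. Its source is globally generated, so we can choose $s$ such that $\theta$ generates $\mathcal O(q(K_X+M))$ at $x$.

Hence the common zero locus of the sections $\theta$ is disjoint from $f^{-1}(y)$. Its image in $U$ is closed and misses $y$, so it misses $\eta$. This proves the claim.

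By Lemma 2.1, $\mathcal E\langle G_q-cqN\rangle$ is nef. Therefore $\operatorname{Sym}^l\mathcal E\otimes\mathcal O_Y(lq(R+P-cN))$ is globally generated for sufficiently divisible $l$. The $l$-th power of (3.1) sends its global sections to sections of
$$lq\big(K_X+L+f^*(R+P-cN)\big).$$
By the claim, the base ideal of these sections contains $\mathcal O(-lqZ)$ on $X_\eta$. ∎

## 4. Proof of Theorem V

### 4.1. The induction

**Proposition 4.1.** *Let $A$ be very ample, let $m\ge1$, and let $0\ne\tau\in H^0(X_\eta,mK_X+A)$. Extend $\tau$ to a section of $mK_X+A+f^*G$ for some divisor $G$ on $Y$, and let $D$ be its divisor. For $c$ and $P$ as in Proposition 3.3, we have*
$$mK_X+A+H+mf^*(P-cN)\succeq D.$$

*Proof.* Choose a very ample $B$ such that $B+iK_X-nH$ is ample for $0\le i<m$. Put $L_{l,i}=B+iK_X+l(mK_X+A)$. We show that
$$L_{l,i}+(lm+i)f^*(P-cN)\succeq lD\qquad(l\ge0,\ 0\le i\le m).\tag{4.1}$$

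For $l=i=0$ this says $B\succeq0$, which is clear. For $i<m$, the divisor
$$L_{l,i}-lD-nH\sim B+iK_X-nH-lf^*G$$
is $f$-ample. So Proposition 3.3 takes us from $(l,i)$ to $(l,i+1)$. To pass from $(l,m)$ to $(l+1,0)$, add $A$ on the left and enlarge $lD$ to $(l+1)D$.

Finally, take $i=0$ and $l$ so large that $H-B/l$ is ample. Divide (4.1) by $l$ and add $H-B/l$. ∎

### 4.2. Direct images

**Theorem 4.2.** *Theorem V holds.*

*Proof.* (1) Let $\varepsilon>0$ be rational. For sufficiently divisible $m$ we have $H^0(X_\eta,mK_X+m\varepsilon H)\ne0$. Proposition 4.1 with $A=m\varepsilon H$ shows that
$$K_X+(\varepsilon+\tfrac1m)H+f^*(P-cN)$$
is pseudo-effective. Let $m\to\infty$, $\varepsilon\to0$, $P\to0$ and $c\to\gamma$.

(2) Adding an effective divisor to $A$, we may assume that $A$ is very ample. The subspaces
$$\operatorname{Tr}^e H^0(X,K_X+q(n+1)H)\subset H^0(X,K_X+(n+1)H)$$
decrease with $e$. They are nonzero for large $e$ by Lemma 2.2. Fix a nonzero element $s$ of their intersection.

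The divisors $m\gamma N-\lfloor m\gamma N\rfloor$ have fixed support and bounded coefficients. So we can fix a divisor $Q_0$ on $Y$ such that
$$Q_0-dH_Y+m\gamma N-\lfloor m\gamma N\rfloor$$
is ample for every $m$. We put
$$A'=A+K_X+(n+1)H+f^*Q_0.$$

Given $m$, let $Q=Q_0-\lfloor m\gamma N\rfloor$. Choose $c$ close to $\gamma$ and $P$ small, so that $Q-R-dH_Y$ is ample for $R=m(P-cN)$. Put $L=mK_X+A+(n+1)H$.

Let $\tau$ and $D$ be as in Proposition 4.1. Then $L+f^*R\succeq D$, and Lemma 3.2 provides $G_q$ and $\mathcal V_q$. Consider the composition
$$F^e_*\mathcal V_q\to F^e_*f_*\mathcal O_X(K_X+qL)\xrightarrow{\ \operatorname{Tr}^e\ }f_*\mathcal O_X(K_X+L).$$
Write $s=\operatorname{Tr}^e(s_q)$. Then $\tau^qs_q\in H^0(X_\eta,K_X+q(L-D))$. So the generic fibre of the image of this composition contains $\operatorname{Tr}^e(\tau^qs_q)=\tau s$.

The sheaf $F^e_*\mathcal V_q\otimes\mathcal O_Y(Q)$ is a direct sum of copies of $F^e_*\mathcal O_Y(qQ-G_q)$. For $1\le i\le d$ we have
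$$qQ-G_q-qiH_Y=q(Q-R-iH_Y)-(G_q-qR).$$
The first bracket is ample and the second takes finitely many values. By Serre vanishing and Lemma 2.2, $F^e_*\mathcal V_q\otimes\mathcal O_Y(Q)$ is globally generated for large $q$.

It follows that $\tau s$ lies in the $k(Y)$-span of
$$H^0(X,K_X+L+f^*Q)=H^0(X,mK_X+A'-f^*\lfloor m\gamma N\rfloor).$$
Neither this space nor $s$ depends on $\tau$. So the space contains $h^0(X_\eta,mK_X+A)$ sections that are linearly independent over $k(Y)$. They define the required injection. ∎

### 4.3. Consequences

**Corollary 4.3.** *Theorems I and II hold.*

*Proof.* Apply Theorem 4.2 with $Y=C$, taking for $N$ an effective canonical divisor. Part (1) is the first assertion of Theorem I. Part (2) gives
$$h^0(X,mK_X+A')\ge h^0(X_\eta,mK_X+A)\cdot h^0(C,\lfloor m\gamma K_C\rfloor).$$
The last factor is at least $1$, and at least $m\gamma(2g-2)-O(1)$. Since $\gamma>0$, this proves (1.2).

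For Theorem II, take $A=0$ and use $h^0(X,mK_X+A')\le h^0(X,mK_X)+O(m^{n-1})$. ∎

**Corollary 4.4.** *If $\Omega_Y$ is nef, then $\kappa_\sigma(X)\ge\kappa_\sigma(X_\eta)$. If $\Omega_Y$ is ample, then $\kappa_\sigma(X)\ge\kappa_\sigma(X_\eta)+\dim Y$.*

*Proof.* Apply Theorem 4.2(2), with $N=0$ in the first case and with $N$ a small positive multiple of $H_Y$ in the second. ∎

## 5. Semipositivity

From now on $Y=C$ is a curve of genus $g\ge1$. We prove the following result.

**Theorem 5.1.** *If $K_X$ is $f$-nef, then $K_X-\operatorname{lct}(f)\,f^*K_C$ is nef.*

Fix $c$ with $0\le c<\operatorname{lct}(f)$, and put $\Delta=K_X-cf^*K_C$. Embed $X$ in $\mathbb P^M$ with hyperplane class $H$. Suppose that its ideal is generated by forms of degree at most $\delta$.

A *multisection* is a morphism $\varphi\colon B\to X$ from a smooth projective curve such that $f\varphi$ is nonconstant. For a divisor $D$ on $X$ we put
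$$\deg_\varphi D=\frac{\deg\varphi^*D}{\deg(f\varphi)}.$$
This does not change when $B$ is replaced by a finite cover.

**Proposition 5.2.** *Assume that $K_X$ is $f$-nef, and let $\beta,\ell>0$. There is an $s>0$ with the following property. For every multisection $\varphi$ with $\deg_\varphi\Delta\le-\beta$ and $\deg_\varphi H\le\ell$, there is a multisection $\varphi'$ with*
$$\deg_{\varphi'}\Delta\le\deg_\varphi\Delta,\qquad\deg_{\varphi'}H\le\deg_\varphi H-s.$$

### 5.1. Heights on jet spaces

Fix a multisection $\varphi$ and an integer $m\ge1$. Put
$$\psi=f\varphi,\qquad\mathcal L=\varphi^*\mathcal O(1),\qquad\lambda_m=1+\tfrac12+\dots+\tfrac1m.$$
Let $x^{(0)}\in H^0(B,\mathcal L)^{M+1}$ be the coordinates of $\varphi$.

Let $J\to B$ parametrize tuples $x^{(1)},\dots,x^{(m)}$ of sections of $\mathcal L^{\oplus(M+1)}$ such that $x(\varepsilon)=\sum_{j=0}^mx^{(j)}\varepsilon^j$ satisfies the equations of $X$ modulo $\varepsilon^{m+1}$. These are the $m$-jets of the affine cone over $X$ along $\varphi$. We have $J=\operatorname{Spec}_B\mathcal A$, where $\mathcal A$ is graded by giving $x^{(j)}$ weight $j$.

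The punctured cone is smooth of dimension $n+1$. Using étale coordinates on it, we see that $\mathcal A$ is locally on $B$ a polynomial ring with $n+1$ generators in each weight $1,\dots,m$. In each of these weights, $\mathcal A_+/\mathcal A_+^2$ is the bundle $\mathcal W$ in the Euler sequence
$$0\to\varphi^*\Omega_X\to\mathcal W\to\mathcal O_B\to0.$$

Let $Z_0=\operatorname{Proj}_B\mathcal A$. Let $\xi=c_1(\mathcal O(l))/l$ for sufficiently divisible $l$, and let $\mathsf b$ be the class of a fibre of $Z_0\to B$. For an integral closed subscheme $Z\subset Z_0$ that dominates $B$ with relative dimension $v$, define
$$\operatorname{ht}(Z)=\frac{\xi^{v+1}\cdot Z}{\xi^v\cdot\mathsf b\cdot Z}.$$

**Lemma 5.3.** *We have $\operatorname{ht}(Z_0)=\lambda_m\deg\varphi^*K_X$.*

*Proof.* Here $v+1=(n+1)m$. By asymptotic Riemann–Roch, the slope of $\mathcal A_l$ divided by $l$ tends to $\operatorname{ht}(Z_0)/(v+1)$ as $l\to\infty$ through sufficiently divisible integers.

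On the other hand, the powers of $\mathcal A_+$ filter $\mathcal A_l$. The associated graded bundle is the sum of the bundles $\bigotimes_j\operatorname{Sym}^{l_j}\mathcal W$ with $\sum_jjl_j=l$. Such a summand has slope $(\sum_jl_j)\deg\mathcal W/(n+1)$.

Over all monomials of weight $l$, the average exponent of a variable of weight $j$ is asymptotic to $l/(j(v+1))$. Indeed, this is the corresponding coordinate of the barycentre of the simplex of exponents. So the limit also equals $\lambda_m\deg\mathcal W/(v+1)$. Finally, $\deg\mathcal W=\deg\varphi^*K_X$. ∎

### 5.2. Cutting by the equations of the fibres

**Lemma 5.4.** *There is an integral closed subscheme $Z\subset Z_0$ that dominates $B$ and satisfies*
$$\operatorname{ht}(Z)\le\lambda_m\deg\varphi^*\Delta+n\deg\psi^*K_C.$$

*Proof.* For a local function $u$ on $C$, write $u(f(x(\varepsilon)))=\sum_ju^{(j)}\varepsilon^j$. Then $u^{(j)}$ is a local section of $\mathcal A_j$. Put $w=\deg\psi^*K_C\ge0$.

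We construct integral subschemes $Z_0\supset Z_1\supset\dots\supset Z_m$ dominating $B$, such that $u^{(1)},\dots,u^{(j)}$ vanish on $Z_j$ for all $u$. At each step the dimension drops by at most one.

Let $\mathcal A'$ be the quotient of $\mathcal A$ by the homogeneous prime ideal of $Z_{j-1}$. In $\mathcal A'$ the map $u\mapsto u^{(j)}$ is a derivation, so it defines a homomorphism $\psi^*\Omega_C\to\mathcal A'_j$. If this is zero, put $Z_j=Z_{j-1}$.

Otherwise we call $j$ *active*. A sufficiently divisible $l$-th power of the homomorphism cuts out an effective Cartier divisor $E$ on $Z_{j-1}$, of class $l(j\xi-w\mathsf b)$. The relative dimension $v$ of $Z_{j-1}$ is at least $(n+1)m-j\ge1$, and
$$\frac{\xi^v\cdot E}{\xi^{v-1}\cdot\mathsf b\cdot E}=\operatorname{ht}(Z_{j-1})-\frac wj.$$
Components of $E$ contained in fibres contribute nonnegatively to the numerator and contribute zero to the denominator. So $E$ has a component $Z_j$ that dominates $B$ and satisfies $\operatorname{ht}(Z_j)\le\operatorname{ht}(Z_{j-1})-w/j$.

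Let $a_j$ be the number of active indices up to $j$. It equals the codimension of $Z_j$ in $Z_0$. Take a general point $b\in B$. The fibre $J_b$ maps onto the $nj$-dimensional space of $j$-jets of $X$ at $\varphi(b)$, with fibres of constant dimension. This map sends the cone over $(Z_j)_b$ into $J_j(X_{\psi(b)})$. By Lemma 2.4,
$$nj-a_j\le(j+1)(n-c),\qquad\text{so}\qquad a_j\ge cj-n.$$
Summation by parts gives
$$\sum_{j\text{ active}}\frac1j=\sum_{j=1}^{m-1}\frac{a_j}{j(j+1)}+\frac{a_m}{m}\ge c\lambda_m-n.$$
Together with Lemma 5.3, this shows that $Z=Z_m$ has the required height. ∎

### 5.3. Breaking multisections

*Proof of Proposition 5.2.* Choose $m$ so large that
$$s:=\frac{\beta\lambda_m-n(2g-2)}{2(n+1)m}\quad\text{satisfies}\quad ms\ge\delta\ell.$$
This is possible because $\lambda_m\to\infty$. Neither $m$ nor $s$ depends on $\varphi$.

*Step 1: a negative curve of jets.* Let $Z$ be given by Lemma 5.4, with relative dimension $v$. Since $v+1\le(n+1)m$, we have $\operatorname{ht}(Z)\le-2(v+1)s\deg\psi$. Hence
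$$(\xi+s\deg\psi\cdot\mathsf b)^{v+1}\cdot Z<0.$$
By Kleiman's theorem [Laz04, §1.4], this class is not nef. So there is a smooth projective curve $B'\to Z$ on which it has negative degree. As $\xi$ is relatively ample, $B'$ dominates $B$, and
$$\xi\cdot B'<-s\deg(B'/C).\tag{5.1}$$
This inequality is preserved under finite covers of $B'$.

After such a cover, the generic point of $B'$ lifts to $J$ minus its vertex. This gives a homomorphism $\rho\colon\mathcal A\to k(B')$ that is nonzero on $\mathcal A_+$. For $b\in B'$, let $o_b$ be the minimum of $\operatorname{ord}_b\rho(z)/\operatorname{wt}(z)$ over local homogeneous generators $z$ of $\mathcal A$. Almost all $o_b$ vanish, and after a further ramified cover they are all integers.

Put $\Lambda=\mathcal O_{B'}(-\sum_bo_b\,b)$. Then $\rho$ maps $\mathcal A_l$ into $\Lambda^l$, and the image generates $\Lambda^l$ when $l$ is sufficiently divisible. Thus $\deg\Lambda=\xi\cdot B'$.

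Replace $B$ by $B'$. We have obtained tuples
$$x^{(j)}\in H^0(B,\mathcal L\otimes\Lambda^j)^{M+1}\qquad(1\le j\le m),$$
not all zero, such that $x(\varepsilon)$ satisfies the equations of $X$ modulo $\varepsilon^{m+1}$.

*Step 2: algebraization.* Let $r\ge1$ be the largest index with $x^{(r)}\ne0$. Then $\deg(\mathcal L\otimes\Lambda^r)\ge0$, so (5.1) gives $r<\ell/s$.

Substituting $x(\varepsilon)$ into an equation of $X$ of degree at most $\delta$ gives a polynomial in $\varepsilon$ of degree at most $\delta r\le m$. It vanishes modulo $\varepsilon^{m+1}$, so it is zero. Therefore $x$ defines a rational map
$$\operatorname{Spec}_B\bigoplus_{l\ge0}\Lambda^l\dashrightarrow X.$$
This map is regular along the zero section $B_0$, where it equals $\varphi$.

*Step 3: breaking.* Complete this line bundle to a ruled surface by adding a section $B_\infty$. At the generic point of $B_\infty$ the rational map is given by $x^{(r)}$. It induces a morphism $\varphi'\colon B\to X$ with
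$$\deg\varphi'^*H\le\deg\mathcal L+r\deg\Lambda\le\deg\varphi^*H-s\deg\psi.\tag{5.2}$$

On the ruled surface, $B_0$ is numerically equivalent to $B_\infty$ plus $-\deg\Lambda>0$ fibres. Resolve the rational map by blowing up points outside $B_0$, and push this relation forward to $X$. We get
$$\varphi_*[B]\equiv\varphi'_*[B]+\Gamma,$$
where $\Gamma$ is an effective sum of rational curves.

Since $g\ge1$, these curves lie in fibres of $f$. So $\deg(f\varphi')=\deg\psi$, and $\Delta\cdot\Gamma=K_X\cdot\Gamma\ge0$. Together with (5.2), this proves the proposition. ∎

*Proof of Theorem 5.1.* The nef cone is closed, so it suffices to show that $\Delta$ is nef for each $c<\operatorname{lct}(f)$. By hypothesis $\Delta$ is nonnegative on curves in fibres.

Suppose that a multisection $\varphi$ has $\deg_\varphi\Delta=-\beta<0$, and put $\ell=\deg_\varphi H$. We can apply Proposition 5.2 repeatedly with the same $s$. After more than $\ell/s$ steps we reach a multisection on which $H$ has negative degree, which is absurd. ∎

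**Corollary 5.5.** *If $K_X$ is $f$-nef, then*
$$K_X^n\ge n\cdot\operatorname{lct}(f)\cdot(2g-2)\cdot(K_X^{n-1}\cdot X_a).$$
*If $K_X\equiv f^*D$ for a $\mathbb Q$-divisor $D$ on $C$, then $\deg D\ge\operatorname{lct}(f)\cdot(2g-2)$.*

*Proof.* The first inequality says that the top self-intersection of the nef divisor in Theorem 5.1 is nonnegative. For the second, intersect that divisor with a multisection. ∎

## 6. An example

We finish by computing both sides of Theorem 5.1 for surfaces of the kind introduced by Raynaud [Ray78]; see also [Muk13]. Let $q>1$ be a power of $p$, let $r>1$ be prime to $p$, and put $\delta=qr$.

Let $C$ be the plane curve with affine equation $v^\delta-v=t_0^{\delta-1}$. It is smooth of genus $(\delta-1)(\delta-2)/2\ge2$, and it has one point $\infty$ at infinity. The form $dt_0$ has no zeros on $U_0=C\setminus\{\infty\}$.

At $\infty$, the function $u=v/t_0$ is a uniformizer, and $t_0^{-1}=u^\delta-u\,t_0^{1-\delta}$. It follows that $t_0-u^{-\delta}=u^{1-\delta}t_0^{2-\delta}$ has order $\delta(\delta-3)+1$. So we can write
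$$t_0=\alpha^\delta t_1+\beta^\delta,\qquad\alpha=u^{\delta-3},\quad\beta=u^{-1},$$
where $t_1$ is a uniformizer at $\infty$. Choose a neighbourhood $U_1$ of $\infty$ on which $t_1$ is regular, $dt_1$ has no zeros, and $u$ is a unit away from $\infty$.

Glue $U_0\times\mathbb P^1$ and $U_1\times\mathbb P^1$ by $z_0=\alpha^rz_1+\beta^r$. Let $X$ be the normalization of this ruled surface in the cyclic extension
$$y_i^r=z_i^q-t_i,\qquad y_0=\alpha^qy_1.$$

**Proposition 6.1.** *The morphism $f\colon X\to C$ has the properties stated in Theorem IV.*

*Proof.* The cover is tame. It is totally ramified along the two disjoint smooth curves $z_i^q=t_i$ and $z_i=\infty$, and unramified elsewhere. So $X$ is smooth.

The curve above $z_i=\infty$ is a section of $f$, so $f$ is smooth along it. The rest of each closed fibre is an integral curve $y^r=(z-z')^q$ with $z'\in k$. This curve is singular, so the fibres have arithmetic genus at least $1$, and $K_X$ is $f$-nef.

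At the cusp, $y$ and $z-z'$ are local coordinates on $X$. Since $q$ and $r$ are coprime, the usual toric resolution of the cusp works in every characteristic. It gives $\operatorname{lct}(f)=\frac1q+\frac1r$.

Let $\Sigma=\{y_i=0\}$ be the curve of cusps. It is smooth and purely inseparable of degree $q$ over $C$, so it has genus $g$. We have $dt_0=\alpha^\delta dt_1$ and $y_0=\alpha^qy_1$. Hence the $r$-th power of the conormal bundle of $\Sigma$ is $f^*\omega_C|_\Sigma$, and $\Sigma^2=-q(2g-2)/r$. By adjunction,
$$K_X\cdot\Sigma=(2g-2)\Big(1+\frac qr\Big)=\Big(\frac1q+\frac1r\Big)f^*K_C\cdot\Sigma.$$
So $K_X-cf^*K_C$ is negative on $\Sigma$ for every $c>\operatorname{lct}(f)$. ∎

**Remark 6.2.** For $\{q,r\}=\{2,3\}$ the fibration is quasi-elliptic, and the computation gives $K_X\equiv\frac56f^*K_C$. So the constant in Theorem I cannot be replaced by $1$, even for fibrations with integral fibres.

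## References

- [Bar71] C. M. Barton, *Tensor products of ample vector bundles in characteristic p*, Amer. J. Math. 93 (1971).
- [BCZ18] C. Birkar, Y. Chen, L. Zhang, *Iitaka $C_{n,m}$ conjecture for 3-folds over finite fields*, Nagoya Math. J. 229 (2018).
- [CEKZ21] P. Cascini, S. Ejiri, J. Kollár, L. Zhang, *Subadditivity of Kodaira dimension does not hold in positive characteristic*, Comment. Math. Helv. 96 (2021).
- [CZ15] Y. Chen, L. Zhang, *The subadditivity of the Kodaira dimension for fibrations of relative dimension one in positive characteristics*, Math. Res. Lett. 22 (2015).
- [Dem11] J.-P. Demailly, *Holomorphic Morse inequalities and the Green–Griffiths–Lang conjecture*, Pure Appl. Math. Q. 7 (2011).
- [Eji17] S. Ejiri, *Weak positivity theorem and Frobenius stable canonical rings of geometric generic fibers*, J. Algebraic Geom. 26 (2017).
- [Eji22] S. Ejiri, *Numerical Kodaira dimension of algebraic fiber spaces in positive characteristic*, preprint.
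- [EZ18] S. Ejiri, L. Zhang, *Iitaka's $C_{n,m}$ conjecture for 3-folds in positive characteristic*, Math. Res. Lett. 25 (2018).
- [Fed83] R. Fedder, *F-purity and rational singularity*, Trans. Amer. Math. Soc. 278 (1983).
- [Fuj78] T. Fujita, *On Kähler fiber spaces over curves*, J. Math. Soc. Japan 30 (1978).
- [GG80] M. Green, P. Griffiths, *Two applications of algebraic geometry to entire holomorphic mappings*, The Chern Symposium 1979, Springer, 1980.
- [Jets] *Constructing rational curves via jets on projective varieties with non-nef canonical bundle*, as cited in S. Liu, *Notes on generative AI for mathematical research*, arXiv:2611.29811.
- [Kaw82] Y. Kawamata, *Kodaira dimension of algebraic fiber spaces over curves*, Invent. Math. 66 (1982).
- [Kaw07] Y. Kawamata, *A product formula for volumes of varieties*, appendix to a paper of D.-Q. Zhang, Math. Ann. 339 (2007).
- [Kee08] D. S. Keeler, *Fujita's conjecture and Frobenius amplitude*, Amer. J. Math. 130 (2008).
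- [Laz04] R. Lazarsfeld, *Positivity in algebraic geometry I*, Springer, 2004.
- [Mor79] S. Mori, *Projective manifolds with ample tangent bundles*, Ann. of Math. 110 (1979).
- [Muk13] S. Mukai, *Counterexamples to Kodaira's vanishing and Yau's inequality in positive characteristics*, Kyoto J. Math. 53 (2013).
- [Mus02] M. Mustață, *Singularities of pairs via jet schemes*, J. Amer. Math. Soc. 15 (2002).
- [Nak04] N. Nakayama, *Zariski-decomposition and abundance*, MSJ Memoirs 14, 2004.
- [Pat14] Zs. Patakfalvi, *Semi-positivity in positive characteristics*, Ann. Sci. Éc. Norm. Supér. 47 (2014).
- [Pat18] Zs. Patakfalvi, *On subadditivity of Kodaira dimension in positive characteristic over a general type base*, J. Algebraic Geom. 27 (2018).
- [Pat20] Zs. Patakfalvi, *Pseudo-effectivity of the relative canonical divisor and uniruledness in positive characteristic*, preprint, 2020.
- [Pău07] M. Păun, *Siu's invariance of plurigenera: a one-tower proof*, J. Differential Geom. 76 (2007).
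- [Ray78] M. Raynaud, *Contre-exemple au "vanishing theorem" en caractéristique $p>0$*, in C. P. Ramanujam: a tribute, Springer, 1978.
- [Sch14] K. Schwede, *A canonical linear system associated to adjoint divisors in characteristic $p>0$*, J. Reine Angew. Math. 696 (2014).
- [Siu98] Y.-T. Siu, *Invariance of plurigenera*, Invent. Math. 134 (1998).
- [Sun08] X. Sun, *Direct images of bundles under Frobenius morphism*, Invent. Math. 173 (2008).
- [TW04] S. Takagi, K.-i. Watanabe, *On F-pure thresholds*, J. Algebra 282 (2004).
- [Vie83] E. Viehweg, *Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces*, Adv. Stud. Pure Math. 1 (1983).
- [Wit21] J. Witaszek, *On the canonical bundle formula and log abundance in positive characteristic*, Math. Ann. 381 (2021).
- [Zha19] L. Zhang, *Subadditivity of Kodaira dimensions for fibrations of three-folds in positive characteristics*, Adv. Math. 354 (2019).
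- [Zhu17] Z. Zhu, *Log canonical thresholds in positive characteristic*, Math. Z. 287 (2017).
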